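\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\Q}{\mathbf Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Anomalous diffusion in planar media]{Anomalous diffusion in planar media: a classification of homogenized limits.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
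We determine all continuous processes that arise by homogenizing diffusions, or nearest neighbor random walks, in the plane.
Unless it stays on a fixed line, such a process is a Brownian motion with drift, time-changed by the inverse of an independent subordinator.
No ellipticity, reversibility, smoothness or mixing is assumed, and the medium may be periodic or random.
Every process of this form occurs, whereas in three dimensions every continuous process occurs.
It follows that Brownian motion and fractional kinetics are the only non-degenerate, continuous, non-random quenched scaling limits of stationary planar environments.
The proof uses the crossing of planar paths to force the limit to regenerate.
For centered periodic media we also dispense with the hypothesis of convergence, by means of an oscillation estimate for the second corrector whose constant is absolute.
\end{abstract}
\maketitle

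\section{Introduction.}\label{s:intro}

A tracer that alternates between moving and sitting in traps is often described, on large scales, by a Brownian motion run with a random clock.
Young~\cite{Young88} studied pipes with side branches and arrays of convection rolls as examples.
Cohn, Iyer, Nolen and Pego~\cite{CINP} proved that the horizontal position of a reflected Brownian motion in a fine comb converges to such a process, and related their comb to flow in fissured media.
Limits of the same kind are known for cellular flows~\cite{HKP,HIKNP}, trap models~\cite{BC07} and heavy tailed conductances~\cite{Cerny11}.
In each case the clock is the inverse of a subordinator that is independent of the Brownian motion, and in each case the proof relies on the particular structure of the model.

We show that in the plane this conclusion does not depend on the model.
Section~\ref{s:ilimits} states the classification of all homogenized limits.
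Section~\ref{s:iperiodic} treats periodic media that are not known in advance to have a limit.

\subsection{Homogenized Limits in the Plane.}\label{s:ilimits}

Let $Z$ be the coordinate process on the Skorokhod space $D([0,\infty);\R^2)$.
A \emph{planar medium} is a Borel set $E\subseteq\R^2$, with a Borel family $(\P^z)_{z\in E}$ of laws of paths in $E$ starting at $z$, of one of two types.
\begin{itemize}
\item A \emph{diffusion}: the paths are continuous, and $Z$ is a time-homogeneous strong Markov process for the usual augmentation of its filtration.
\item A \emph{walk}: $E$ is the vertex set of a countable graph embedded in the plane with straight edges.
The process jumps along edges, finitely often in bounded time.
At each jump time $\rho$, the conditional law of $Z_{\rho+\cdot}$ given the past is $\P^{Z_\rho}$.
\end{itemize}
The first type includes elliptic operators with arbitrary drift, reflected and sticky diffusions, and diffusions on embedded graphs.
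The second includes nearest neighbor walks on $\Z^2$, in discrete or continuous time, with arbitrary transition probabilities and holding time distributions.

Let $X$ be a continuous process with $X_0=0$.
A sequence of planar media $Z^n$ \emph{homogenizes to $X$} if, for every $x\in\R^2$, there are initial distributions $\mu_n^x$ under which $Z^n$ converges in law to $x+X$.
By a diagonal argument, it is enough to check this for a dense set of $x$.
We call the sequence \emph{periodic} if the $n$-th medium is invariant under a lattice $\Lambda_n$ whose covering radius $\sup_z\dist(z,\Lambda_n)$ tends to $0$.
In that case it is enough to check $x=0$.

A \emph{delayed subordinator} is a process $S_s=S_0+\tilde S_s$, where $\tilde S$ is a subordinator that may be killed (sent to $\infty$), and $S_0\in[0,\infty]$ is independent of $\tilde S$.
Its Laplace exponent $\Phi$ satisfies
\begin{equation}\label{e:Phi}
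  \E e^{-\lambda\tilde S_s}=e^{-s\Phi(\lambda)}\,,\qquad
  \Phi(\lambda)=\kappa\lambda+\lambda\int_0^\infty e^{-\lambda t}w(t)\,dt\,,
\end{equation}
with $\kappa\ge0$ and $w\ge0$ non-increasing.
The function $\Phi$ is unbounded exactly when $\tilde S$ is strictly increasing until it is killed.
The \emph{inverse} $L_t=\inf\{s: S_s>t\}$ is then finite and continuous.
Our main result is the following.

\begin{theorem}\label{t:main}
Suppose that a sequence of planar media homogenizes to $X$.
Then at least one of the following holds.
\begin{enumerate}
\item[(i)] The process $X$ is confined to a line: some deterministic line almost surely contains its whole path.
\item[(ii)] The process $X$ has the law of
\begin{equation}\label{e:limit}
  t\mapsto\sigma W_{L_t}+b\,L_t\,.
\end{equation}
Here $\sigma$ is a constant $2\times2$ matrix, $b\in\R^2$, $W$ is a standard planar Brownian motion, and $L$ is the inverse of a delayed subordinator that is independent of $W$ and has unbounded Laplace exponent.
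\end{enumerate}
\end{theorem}

The list cannot be shortened, and it has no analogue in three dimensions.

\begin{proposition}\label{p:converse}
Every process of the form~\eqref{e:limit}, and every continuous process that starts at $0$ and is confined to a line, is the homogenized limit of a periodic sequence of planar media.
In $\R^3$, every continuous process starting at $0$ is the homogenized limit of a periodic sequence of diffusions.
\end{proposition}

For example, no planar medium homogenizes to a planar fractional Brownian motion with Hurst index other than $1/2$, or to a L\'evy walk with two directions of flight.

The difficulty in Theorem~\ref{t:main} is that the microscopic position of $Z^n$ is invisible in the limit, and can store information about the past.
In $\R^3$ it can store everything.
In the plane, we consider the expected value of a functional of the future increments, as a function of the current position.
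A piece of trajectory on which this function is large cannot meet a piece on which it is small.
However, two planar paths that do not lie on parallel lines can always be translated so that they cross.
This forces the limit to forget its past whenever it moves.
Intersections of planar trajectories were combined with martingale convergence in a related way by Zerner and Merkl~\cite{ZM01}, in their zero--one law for random walks in random environment.
\medskip

Theorem~\ref{t:main} determines the possible effective equations.
It also upgrades PDE homogenization to a functional limit theorem.

\begin{corollary}\label{c:pde}
Let $X$ be a homogenized limit that is not confined to a line.
With the notation above, and $\psi(q)=\frac12|\sigma^Tq|^2-i\,b\cdot q$, we have
\begin{equation}\label{e:MW}
  \lambda\int_0^\infty e^{-\lambda t}\,\E e^{iq\cdot X_t}\,dt
  =1-\frac{\psi(q)}{\Phi(\lambda)+\psi(q)}\,\E e^{-\lambda S_0}\,.
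\end{equation}
Moreover, consider a periodic sequence of planar diffusions whose laws are tight in $C([0,\infty);\R^2)$, with $Z^n_0\to0$.
If the laws of $Z^n_t$ converge for each $t$, and no line carries all the limits, then the processes $Z^n$ converge in law.
\end{corollary}

When $S_0=0$, identity~\eqref{e:MW} is the Fourier--Laplace transform of the equation
\[
  \kappa\,\partial_tu+\int_0^tw(t-s)\,\partial_su\,ds=\tfrac12\,\sigma\sigma^T\!:\nabla^2u+b\cdot\nabla u
\]
for $u(x,t)=\E u_0(x+X_t)$.
Thus a planar effective equation is always local in space, and its memory is described by a single scalar kernel.
The Basset type equation obtained for the comb in~\cite{CINP} is a one dimensional equation of this form.

We next consider a fixed random medium.
It is \emph{stationary} if $\Z^2$ acts on the space of environments by measure preserving maps $\vartheta_k$, and the medium $\vartheta_k\omega$ is the medium $\omega$ translated by $-k$.
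The initial distribution may depend measurably on $\omega$.

\begin{corollary}\label{c:random}
Consider a stationary random planar medium, and let $a_T\to\infty$ as $T\to\infty$.
Suppose that the quenched law of $(Z_{Tt}/a_T)_{t\ge0}$ converges in probability to the non-random law of a continuous process $X$.
If $X$ leaves the origin immediately and is not confined to a line, then it has the law of $\sigma W_L$, where $\sigma$ is invertible, $S_0=0$, and $\Phi(\lambda)=\lambda^\beta$ for some $\beta\in(0,1]$.
The normalization $a_T$ is regularly varying with index $\beta/2$.
\end{corollary}

The limit is therefore a Brownian motion ($\beta=1$) or a fractional kinetics process ($\beta<1$).
In particular, power law superdiffusion, which does occur in stationary flows~\cite{ABK26a}, never has a limit of this kind.
Quenched limits that remain random, such as the one in~\cite{ABK26b}, are outside the scope of our results.

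The closest earlier classification is due to \v Cern\'y and Wassmer~\cite{CW15}, who proved a conjecture of Ben Arous, Cabezas, \v Cern\'y and Royfman~\cite{BCCR15}.
They show that Brownian motion and fractional kinetics are the only annealed limits of a centered, finite range random walk on $\Z^d$, $d\ge2$, slowed down by i.i.d.\ traps.
There the trajectory is an ordinary random walk, independent of the traps, and only the clock has to be identified.
Our result is planar and quenched, but it allows any dependence in the environment, and the Brownian nature of the trajectory is part of the conclusion.

On the analytic side, memory terms have been derived for double porosity media with a prescribed two-phase structure, both periodic and random~\cite{ADH90,APZ21,BDG25}.
For symmetric, uniformly coercive energies, Briane and Casado-D\'iaz~\cite{BCD07} proved that planar limits are local in space, while Camar-Eddine and Seppecher~\cite{CS02} obtained general non-local Dirichlet forms as limits in three dimensions.
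Theorem~\ref{t:main} and Proposition~\ref{p:converse} establish such a dichotomy for the full law of the process, with no symmetry or coercivity.

\begin{remark}[Fissured media]
Let $a^\ep$ be symmetric, $\ep$-periodic, elliptic for each $\ep$, and bounded uniformly in $\ep$.
Start the diffusion with generator $\nabla\cdot a^\ep\nabla$ from the uniform distribution on a period cell.
These processes are tight by the Lyons--Zheng decomposition~\cite{LZ88}.
Hence Theorem~\ref{t:main} describes all their limit points, whatever the geometry and the contrast.
This includes the planar case of the fissured medium diffusion discussed in~\cite[\S1.2]{CINP}.
\end{remark}

\subsection{Centered Periodic Media.}\label{s:iperiodic}

Theorem~\ref{t:main} assumes that a continuous limit exists.
For periodic media without effective drift, a small first corrector is all that one needs.

Identify $\R^2$ with $\C$.
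Consider a diffusion on a closed set $E$ that is invariant under a lattice $\Lambda$ and almost surely exits every bounded set.
We call it \emph{centered} if there are continuous $\Lambda$-periodic functions $\chi,\phi\colon E\to\C$ such that, with $h(z)=z+\chi(z)$,
\begin{equation}\label{e:correctors}
  h(Z_t)\quad\text{and}\quad h(Z_t)^2+\phi(Z_t)\quad\text{are local martingales under every }\P^z\,.
\end{equation}
For a smooth elliptic generator, $\chi$ and $\phi$ are first and second order correctors.
By the Fredholm alternative they exist exactly when the effective drift vanishes and the effective covariance is a multiple of the identity.
The latter can be arranged by a linear change of coordinates.
We write $h=h_1+ih_2$, and set
\[
  \ep=\max\Big\{\sup_{z\in\R^2}\dist(z,\Lambda),\ \sup_E|\chi|\Big\}\,,\qquad
  A_t=\tfrac12\big(\langle h_1(Z)\rangle_t+\langle h_2(Z)\rangle_t\big)\,.
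\]
The speed of the process is unrestricted, so we parametrize its space-time graph by $u=t+A_t$.

\begin{theorem}\label{t:periodic}
Let $Z^n$ be centered periodic diffusions with $\ep_n\to0$ and $Z^n_0\to0$ in law, and let $T^n$ be the inverse of $t\mapsto t+A^n_t$.
Then along a subsequence, in law and locally uniformly in $u$,
\begin{equation}\label{e:graph}
  \big(T^n_u,\,Z^n(T^n_u)\big)\longrightarrow\big(u-\hat L_u,\,W(\hat L_u)\big)\,.
\end{equation}
Here $\hat L$ is the inverse of $s\mapsto s+S_s$, for a delayed subordinator $S$ independent of the Brownian motion $W$.
If the Laplace exponent of $S$ is unbounded, then $Z^n$ converges in law to $W_L$ along this subsequence, where $L$ is the inverse of $S$.
\end{theorem}

If the exponent is bounded, the limiting curve in~\eqref{e:graph} describes a particle that travels from trap to trap in zero time.
The main step in the proof is an oscillation estimate that does not depend on the coefficients or on the domain.

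\begin{proposition}\label{p:osc}
For every centered periodic diffusion and all $z,z'\in E$, we have $|\phi(z)-\phi(z')|\le10^6\,\ep^2$.
\end{proposition}

Planarity also gives large scale ellipticity for martingale walks in the work of Chelkak, Laslier and Russkikh~\cite{CLR23}, under a different hypothesis.

\begin{remark}[The first corrector]
One has $\chi=0$ for generators $a:\nabla^2$.
If a smooth elliptic generator is invariant under reflection in the lines $z_1\in\delta\Z$ and $z_2\in\delta\Z$, then one can take $h_i=z_i$ on the lines $z_i\in\delta\Z$.
The maximum principle then gives $|\chi_i|\le\delta$.
This covers the standard cellular flow at any P\'eclet number.
\end{remark}

\begin{remark}[Combs with arbitrary teeth]
A comb has a single spine, so it is not homogeneous vertically.
However, a simply connected Lipschitz comb of period $\delta$ and finite height is mapped onto a strip $\R\times(0,H)$ by a conformal map $F$ with $F(z+\delta)=F(z)+\delta$.
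Unfolding the strip by reflections turns its reflected Brownian motion into a time-changed planar Brownian motion.
This is centered, with $\Lambda=\delta\Z\times2H\Z$ and $\chi=\phi=0$.
So if $\delta,H\to0$, Theorem~\ref{t:periodic} describes the limits of the horizontal coordinate $\re F(Z)$, whatever the shape of the teeth.
For the combs of~\cite{CINP}, the exponent found there is $\Phi(\lambda)=\lambda+\frac\alpha2\sqrt{2\lambda}\tanh(h_0\sqrt{2\lambda})$.
\end{remark}

\subsection*{Plan of this paper}
In Section~\ref{s:limit} we study the process~\eqref{e:limit}, prove Proposition~\ref{p:converse}, and deduce the corollaries from Theorem~\ref{t:main}.
Section~\ref{s:main} contains the proof of Theorem~\ref{t:main}.
Theorem~\ref{t:periodic} and Proposition~\ref{p:osc} are proved in Section~\ref{s:periodic}.

\section{The Limit Process.}\label{s:limit}

\subsection{Construction via Random Walks.}

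We need a version of the standard limit theorem for continuous time random walks (compare~\cite{MS08}).
We include the proof because we allow delays and killing.

For each $j$, let $(\xi_k,\zeta_k)_{k\ge0}$ be independent pairs in $\R^2\times(0,\infty]$, identically distributed for $k\ge1$, with $|\xi_k|\le r_j\to0$.
We suppress their dependence on $j$.
Put $T_k=\zeta_0+\dots+\zeta_{k-1}$, and let
\[
  Y^j_t=\xi_0+\dots+\xi_{k-1}\qquad\text{for }T_k\le t<T_{k+1}\,.
\]
Given $N=N_j\to\infty$, set $V^j_s=\sum_{1\le k\le Ns}\xi_k$ and $S^j_s=\sum_{0\le k\le Ns}\zeta_k$.
The inverse $L^j$ of $S^j$ equals $k/N$ on $[T_k,T_{k+1})$, so
\begin{equation}\label{e:YVL}
  |Y^j_t-V^j(L^j_t)|\le2r_j\,.
\end{equation}

\begin{lemma}\label{l:ctrw}
Suppose that $\zeta_0\to S_0$ in law, and that for all $\lambda>0$
\begin{equation}\label{e:array}
  N\,\E\xi_1\to b\,,\qquad N\,\E\xi_1\xi_1^T\to\sigma\sigma^T\,,\qquad N\,\E(1-e^{-\lambda\zeta_1})\to\Phi(\lambda)\,.
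\end{equation}
Then $(V^j,S^j)$ converges in law to $(V,S)$, locally uniformly in the first component and at rational times in the second.
Here $V_s=\sigma W_s+bs$, and $S$ is an independent delayed subordinator with exponent $\Phi$.
If $\Phi$ is unbounded, then $Y^j$ converges in law to the process~\eqref{e:limit}.
\end{lemma}

\begin{proof}
The convergence of $V^j$ is the invariance principle for triangular arrays with uniformly small steps.
Since
\[
  N\,\big|\E(1-e^{iq\cdot\xi_1})(1-e^{-\lambda\zeta_1})\big|\le|q|\,r_j\,N\,\E(1-e^{-\lambda\zeta_1})\to0\,,
\]
we have $N\,\E(1-e^{iq\cdot\xi_1-\lambda\zeta_1})\to\psi(q)+\Phi(\lambda)$.
The increments are independent, so this gives the joint convergence and the independence of $V$ and $S$.

Now let $\Phi$ be unbounded.
By the Skorokhod representation we may assume that the convergence is almost sure.
For rational $s<L_t$ we have $S_s<t$, by strict monotonicity, and for rational $s>L_t$ we have $S_s>t$.
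Hence $L^j_t\to L_t$ for every $t$.
These functions are monotone and $L$ is continuous, so the convergence is locally uniform.
We conclude using~\eqref{e:YVL}.
\end{proof}

\subsection{Realizing the Limits (Proposition~\ref{p:converse}).}

\begin{proof}[Proof of Proposition~\ref{p:converse}]
Given~\eqref{e:limit}, choose orthonormal coordinates in which $\sigma\sigma^T$ is diagonal, with entries $s_1,s_2$.
For small $\delta$ let $N=(s_1+s_2+2\sqrt\delta)/\delta^2$.
Consider the walk on $\delta\Z^2$ whose holding times are independent copies of $\tilde S_{1/N}$, and which takes the step $\pm\delta e_i$ with probability $(s_i+\sqrt\delta\pm\delta b_i)/(2N\delta^2)$.
Add a vertex at the center of each square, where the walk waits for a time distributed as $S_0+\delta$ and then jumps to the lower left corner.
Started from a center next to the origin, this walk satisfies the hypotheses of Lemma~\ref{l:ctrw} as $\delta\to0$.

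Next suppose that $X$ is confined to the line $\R e$.
Its law is a weak limit of laws carried by finitely many paths $f_1e,\dots,f_me$, all constant after some time $T$.
Choose an arbitrarily fine lattice with no non-zero vector parallel to $e$.
For small $\eta>0$, the arcs
\[
  t\mapsto f_i(t)\,e+\eta\,(2i+t/T)\,e^\perp\,,\qquad 0\le t\le T\,,
\]
are injective, and they and their lattice translates are pairwise disjoint.
Deterministic motion along these arcs, stopped at their ends, is a periodic diffusion.
An initial distribution on the starting points of the arcs gives the required approximation.

In $\R^3$, approximate the law of $X$ by one carried by finitely many polygonal paths.
If their vertices are in general position, they are injective, and they and their translates by $\delta\Z^3$ are pairwise disjoint.
The same construction applies.
\end{proof}

\subsection{Effective Equations and Scaling (Corollaries~\ref{c:pde} and~\ref{c:random}).}

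Note that $\sigma\ne0$ whenever the process~\eqref{e:limit} is not confined to a line.

\begin{proof}[Proof of Corollary~\ref{c:pde}]
Let $\mathbf e$ be an independent exponential time of rate $\lambda$.
For almost every $s$ we have $\P(L_{\mathbf e}>s)=\P(S_s<\mathbf e)=e^{-s\Phi(\lambda)}\,\E e^{-\lambda S_0}$.
The left side of~\eqref{e:MW} equals $\E e^{-\psi(q)L_{\mathbf e}}$, and~\eqref{e:MW} follows.

Letting $|\sigma^Tq|\to\infty$ in~\eqref{e:MW} shows that the one-time marginals determine $\E e^{-\lambda S_0}$, which is positive.
They then determine $\psi(q)/\Phi(\lambda)$, and hence the pair $(\psi,\Phi)$ up to a common positive factor.
This factor does not affect the law of~\eqref{e:limit}.
In the second assertion, every limit point is a homogenized limit that is not confined to a line, and all limit points have the same marginals.
So there is only one.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:random}]
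Let $\mu_\omega$ be the initial distribution.
Given $x$, let $k\in\Z^2$ be a point nearest to $a_Tx$, and start the medium $\omega$ from the translate of $\mu_{\vartheta_k\omega}$ by $k$.
By stationarity, the quenched law of $Z_{T\cdot}/a_T$ converges in probability to that of $x+X$.
Along a subsequence this holds almost surely for all rational $x$.
Thus for almost every $\omega$ the rescaled media homogenize to $X$, and $X$ has the form~\eqref{e:limit}.
Since $X$ leaves the origin immediately, $S_0=0$, and so $X_t$ is non-degenerate for every $t>0$.

The annealed laws also converge to that of $X$.
By Lamperti's theorem~\cite{Lamperti62}, $a_T$ is regularly varying with some index $H>0$, and $X_{c\,\cdot}$ has the law of $c^HX$ for all $c>0$.
Now~\eqref{e:MW} gives
\[
  \psi(c^Hq)/\Phi(c\lambda)=\psi(q)/\Phi(\lambda)\,.
\]
The real part yields $\Phi(c\lambda)=c^{2H}\Phi(\lambda)$, and then the imaginary part yields $b=0$.
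Since $\Phi$ is concave, $\beta=2H\le1$.
We may normalize $\Phi(1)=1$ by rescaling $\sigma$.
Finally, $\sigma$ is invertible because $X$ is not confined to a line.
\end{proof}

\section{Classification of the Limits (Theorem~\ref{t:main}).}\label{s:main}

The proof rests on three lemmas.
Let $\cP=C([0,1];\R^2)$, with the uniform distance.
For a continuous path $\omega$ and $s<t$, let $\omega[s,t]\in\cP$ be its restriction to $[s,t]$, affinely reparametrized.
We say that $\alpha,\beta\in\cP$ \emph{cross} if there is $\eta>0$ such that every path within distance $\eta$ of $\alpha$ meets every path within distance $\eta$ of $\beta$.

\begin{lemma}\label{l:cross}
Let $\alpha,\beta\in\cP$ be non-constant, and suppose that they do not lie on two parallel (possibly equal) lines.
Then $\alpha$ crosses some translate of $\beta$.
\end{lemma}

Realize the limit $X$ as the coordinate process on the space of continuous paths, with law $\P$ and filtration $\cF_t=\sigma(X_s:s\le t)$.
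Write $\theta_t\omega=\omega_{t+\cdot}-\omega_t$.
An \emph{arrival time} is a time $\tau\in(0,\infty]$ with two properties:
\begin{enumerate}
\item it is the limit of a non-decreasing sequence of finite stopping times $\tau_j<\tau$;
\item if $\tau<\infty$, then $X$ is non-constant on $[t,\tau]$ for every $t<\tau$.
\end{enumerate}
We set $\cF_{\tau-}=\bigvee_j\cF_{\tau_j}$.
Both $\tau$ and the path stopped at $\tau$ are $\cF_{\tau-}$-measurable.
For example, if $T$ is a stopping time and $r>0$, then $\inf\{t\ge T:|X_t-X_T|=r\}$ is an arrival time.
So is the first time that $X$ is at distance $r$ from a given line through the origin.
In both cases one obtains $\tau_j$ by replacing $r$ with $r-r/j$ and taking the minimum with $j$.

Let $F(\omega)=f(\omega_{t_1},\dots,\omega_{t_m})$, where $f$ is continuous with values in $[0,1]$.
For $\ell>0$ and c\`adl\`ag $\omega$ define
\begin{equation}\label{e:G}
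  G_t(\omega)=\frac1\ell\int_t^{t+\ell}F(\theta_r\omega)\,dr\,,\qquad\text{so that}\qquad|G_t-G_s|\le\frac{|t-s|}\ell\,.
\end{equation}
For an arrival time $\tau$, let $p_\tau=\E(G_\tau(X)\mid\cF_{\tau-})$ on the event $\{\tau<\infty\}$.

\begin{lemma}\label{l:predict}
Fix $F$, $\ell$ and $a\in(0,1)$.
There are closed sets $\cH^+,\cH^-\subseteq\cP$, each stable under passing to subpaths, with the following properties.
\begin{enumerate}
\item No path in $\cH^+$ crosses a path in $\cH^-$.
\item Let $x\in\R^2$ and let $\tau$ be an arrival time.
Almost surely on $\{\tau<\infty,\ \pm(p_\tau-a)>0\}$, we have $x+X[\tau-\delta,\tau]\in\cH^\pm$ for all small $\delta>0$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{l:regen}
Suppose that $X$ is not almost surely constant, and that there is a law $\Q$ with the following property.
For every arrival time $\tau$, the conditional law of $\theta_\tau X$ given $\cF_{\tau-}$ is $\Q$ on $\{\tau<\infty\}$.
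Then alternative \textup{(ii)} of Theorem~\ref{t:main} holds.
\end{lemma}

We first show how these lemmas imply the theorem.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Assume that $X$ is not confined to a line, and fix $F$ and $\ell$.
Let $\tau$ be an arrival time, and suppose $\tau<\infty$.
If $X[\tau-\delta,\tau]$ lies on a line for small $\delta$, let $d_\tau$ be the unoriented direction of that line.
Otherwise put $d_\tau=*$.
We claim that for any arrival times $\tau,\tau'$, and $\P\otimes\P$-almost every $(\omega,\omega')$ with $\tau(\omega)$ and $\tau'(\omega')$ finite,
\begin{equation}\label{e:dichotomy}
  p_\tau(\omega)\ne p_{\tau'}(\omega')\quad\Longrightarrow\quad d_\tau(\omega)=d_{\tau'}(\omega')\ne*\,.
\end{equation}

By symmetry it suffices to consider pairs with $p_\tau(\omega)>a>p_{\tau'}(\omega')$, for a fixed rational $a$.
Put $\alpha_\delta=\omega[\tau-\delta,\tau]-\omega_\tau$ and $\beta_\delta=\omega'[\tau'-\delta,\tau']-\omega'_{\tau'}$, and define
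\[
  K^+_\delta=\{y\in\R^2:y+\alpha_\delta\in\cH^+\}\,,\qquad K^-_\delta=\{y\in\R^2:y+\beta_\delta\in\cH^-\}\,.
\]
These sets are closed, and they increase as $\delta$ decreases.
The sets $\cH^\pm$ and the variables $p_\tau,p_{\tau'}$ do not depend on the point $x$ in Lemma~\ref{l:predict}.
So by Fubini's theorem, for almost every such pair $(\omega,\omega')$, both $\bigcup_\delta K^+_\delta$ and $\bigcup_\delta K^-_\delta$ have full Lebesgue measure.
Hence $K^+_\delta\cap K^-_\delta$ has positive measure for some $\delta$.
By Steinhaus' theorem, the difference set $K^-_\delta-K^+_\delta$ contains a ball $B(0,r)$.
Decreasing $\delta$ preserves this, and lets us assume that $\alpha_\delta$ and $\beta_\delta$ lie in $B(0,r/2)$.

Suppose that $\alpha_\delta$ and $\beta_\delta$ do not lie on parallel lines.
By Lemma~\ref{l:cross}, $\alpha_\delta$ crosses $y+\beta_\delta$ for some $y$.
These paths meet, so $|y|<r$, and $y=y^--y^+$ with $y^\pm\in K^\pm_\delta$.
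Then $y^++\alpha_\delta\in\cH^+$ crosses $y^-+\beta_\delta\in\cH^-$, which is impossible.
This proves~\eqref{e:dichotomy}.

Next we show that all the variables $p_\tau$ are almost surely equal to one constant.
If not, there are $\tau,\tau'$ and $a$ for which the events $\{p_\tau>a\}$ and $\{p_{\tau'}<a\}$ both have positive probability.
By~\eqref{e:dichotomy} and Fubini's theorem, there is a deterministic direction $e$ such that almost surely $d_\tau=e$ on the first event and $d_{\tau'}=e$ on the second.
Let $\tau''$ be the first time that $X$ is at distance $r$ from the line $\R e$.
For small $r$ it is finite with positive probability.
The distance is less than $r$ before $\tau''$, so $d_{\tau''}\ne e$.
Applying~\eqref{e:dichotomy} to $(\tau,\tau'')$ gives $p_{\tau''}>a$ almost surely on $\{\tau''<\infty\}$.
Applying it to $(\tau',\tau'')$ gives $p_{\tau''}<a$, a contradiction.

As $\ell\to0$, $G_\tau(X)$ converges boundedly to $F(\theta_\tau X)$.
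Therefore $\E(F(\theta_\tau X)\mid\cF_{\tau-})$ is, on $\{\tau<\infty\}$, a constant that does not depend on $\tau$.
The functions $F$ determine laws on path space, so Lemma~\ref{l:regen} applies.
\end{proof}

The three lemmas are proved in Sections~\ref{s:cross}--\ref{s:regen}.

\subsection{Crossing of Translates (Lemma~\ref{l:cross}).}\label{s:cross}

It is known that $\alpha$ meets $y+\beta$ for an open set of $y$~\cite{BJJ}.
We need an intersection that survives perturbation of the paths.
This requires a separate argument, as the paths could be space filling.

\begin{proof}[Proof of Lemma~\ref{l:cross}]
Suppose that $\alpha$ crosses no translate of $\beta$.
The same is then true of their subpaths, traversed in either direction.
We show that $\alpha$ and $\beta$ lie on parallel lines.

Call a closed interval $J\subseteq[0,1]$ rational if its endpoints are.
The boundary of a compact convex set contains only countably many maximal segments.
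So we can rotate coordinates in such a way that, for every rational $J$, each of $\alpha(J)$ and $\beta(J)$ has a unique leftmost point and a unique rightmost point.
The \emph{width} of a path is the length of its horizontal projection.
Let $d_0>0$ be the smaller of the widths of $\alpha$ and $\beta$.

A \emph{span} of width $d>0$ is a subpath, possibly reversed, that starts on a vertical line, ends on the vertical line at distance $d$ to the right, and is strictly between these lines at all other times.
Its \emph{rise} is its vertical displacement.
Both $\alpha$ and $\beta$ have spans of every width $d\le d_0$.
\smallskip

\emph{Step 1: all spans of $\alpha$ or $\beta$ of width $d\le d_0$ have the same rise $\Delta(d)$.}
It suffices to compare a span $\alpha'\in\cP$ of $\alpha$ with a span $\beta'\in\cP$ of $\beta$.
If their rises differ, translate $\beta'$ so that both span the same strip, and their starting points and end points are in opposite vertical order.
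Consider $\alpha'(s)-\beta'(t)$ on the boundary of $[0,1]^2$.
At the corners $(0,0)$ and $(1,1)$ it lies on opposite open halves of the vertical axis.
Its horizontal component is positive on one of the open boundary arcs between these corners, and negative on the other.
So this loop avoids the origin and winds around it once.
That persists under small perturbations of $\alpha'$ and $\beta'$, and forces a zero in the square.
Hence $\alpha'$ crosses $\beta'$, a contradiction.
\smallskip

\emph{Step 2: $\Delta$ is linear on $(0,d_0)$.}
Let $\gamma=(\gamma_1,\gamma_2)$ be a span of width $d_0$, translated to start at the origin.
For $0<x<y<d_0$, let $T(y)$ be the first time that $\gamma_1=y$, and let $R(x,y)$ be the last time before $T(y)$ that $\gamma_1=x$.
The restrictions of $\gamma$ to $[0,T(y)]$ and $[R(x,y),T(y)]$ are spans.
Thus $\Delta(y)=\gamma_2(T(y))$, which tends to $0$ as $y\to0$, and
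\begin{equation}\label{e:rise}
  \Delta(y-x)=\Delta(y)-\gamma_2(R(x,y))\,.
\end{equation}
The function $R(\cdot,y)$ is increasing and right continuous.
It can jump at $x$ only if $x$ is the value of $\gamma_1$ at a local minimum, and there are only countably many such values.
Given $d\in(0,d_0)$, choose $x\in(0,d_0-d)$ that is not one of them, and put $y=x+d$.
Varying $x$ in~\eqref{e:rise}, with $y$ fixed, shows that $\Delta$ is continuous at $d$.

Since $T$ is left continuous, we have $R(x,y-r)=R(x,y)$ for all small $r>0$.
For such $r$, equation~\eqref{e:rise} gives
\[
  \Delta(y-x)-\Delta(y-x-r)=\Delta(y)-\Delta(y-r)\,.
\]
So the upper left Dini derivative of $\Delta$ has the same value $p$ at all points of $(0,d_0)$.
By Dini's theorem~\cite[Ch.~VI]{Saks}, the difference quotients of a continuous function on an interval have the same infimum and supremum as this derivative.
Hence $p$ is finite and $\Delta(d)=pd$.
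\smallskip

\emph{Step 3: both paths lie on lines of slope $p$.}
Call $z_2-pz_1$ the height of a point $z$.
Let $I$ be a rational interval on which $\alpha$ is non-constant and has width less than $d_0$.
If $J\subseteq I$ is rational and $\alpha$ is non-constant on $J$, then the leftmost and rightmost points of $\alpha(J)$ are joined by a span.
By Step~2 they have the same height, which we denote by $H(J)$.

Let $J'\subseteq I$ be a rational interval adjacent to $J$, on which $\alpha$ has smaller width than on $J$.
Then $\alpha(J')$ cannot contain both extreme points of $\alpha(J\cup J')$.
One of them is therefore an extreme point of $\alpha(J)$, and $H(J\cup J')=H(J)$.
By uniform continuity, finitely many such enlargements lead from $J$ to $I$.
Thus $H(J)=H(I)$.
Every point of $\alpha(I)$ belongs to sets $\alpha(J)$ of arbitrarily small positive diameter, so the height is constant on $\alpha(I)$.
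Dividing $[0,1]$ into short rational intervals shows that the height is constant along $\alpha$.
The same argument applies to $\beta$.
\end{proof}

\subsection{Predictions Along a Path (Lemma~\ref{l:predict}).}\label{s:predict}

This is the only place where the media $Z^n$ are used.

\begin{proof}[Proof of Lemma~\ref{l:predict}]
For $z$ in the state space of the $n$-th medium, let $v_n(z)=\E^z_nG_0(Z)$.
Put $U^+_n=\{v_n>a\}$ and $U^-_n=\{v_n<a\}$.
If the medium is a walk, add to each of these sets the edges that have both ends in it.
In either case $U^+_n$ and $U^-_n$ are disjoint subsets of the plane.
Let $\cH^\pm_n$ be the set of paths in $\cP$ with image in $U^\pm_n$.

The space $\cP$ is separable and distance functions are $1$-Lipschitz.
After passing to a subsequence, $\dist(\gamma,\cH^\pm_n)$ therefore converges in $[0,\infty]$ for every $\gamma\in\cP$.
Let $\cH^\pm$ be the set of $\gamma$ for which the limit is $0$.
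These sets are closed and stable under passing to subpaths.
Property~(1) holds because $U^+_n$ and $U^-_n$ are disjoint.
We prove~(2) for $\cH^+$; the other case follows on replacing $F$ by $1-F$ and $a$ by $1-a$.
\smallskip

\emph{Step 1: fixed times.}
Fix $x$, and for $s\ge0$ and $\delta>0$ let $B_{s,\delta}$ be the event that $x+X[s,s+\delta]$ is constant or belongs to $\cH^+$.
We claim that
\begin{equation}\label{e:fixed}
  \E\big(G_s(X);A\big)\le\Big(a+\frac\delta\ell\Big)\P(A)+\P(A\cap B_{s,\delta})\qquad\text{for all }A\in\cF_s\,.
\end{equation}

Start $Z^n$ from $\mu^x_n$.
For a walk, let $\rho_n$ be the first jump time after $s$ at which $v_n(Z^n)\le a$.
For a diffusion, let $\rho_n=\inf\{t\ge s:v_n(Z^n_t)\le a\}$.
In that case the strong Markov property shows that $v_n(Z^n_t)$ is the optional projection of the bounded continuous process $G_t(Z^n)$.
It is therefore almost surely right continuous~\cite[VI.47]{DM82}.
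So for both types of media,
\[
  \E\big(G_{\rho_n}(Z^n)\mid\cF^{Z^n}_{\rho_n}\big)=v_n(Z^n_{\rho_n})\le a\qquad\text{on }\{\rho_n<\infty\}\,.
\]
Let $g$ be a continuous function, with values in $[0,1]$, of finitely many positions at times in $[0,s]$.
Write $g_n=g(Z^n-x)$.
On $\{\rho_n\le s+\delta\}$ we have $G_s\le G_{\rho_n}+\delta/\ell$ by~\eqref{e:G}, and on the complement we use $G_s\le1$.
This gives
\begin{equation}\label{e:prelimit}
  \E\big(g_nG_s(Z^n)\big)\le\Big(a+\frac\delta\ell\Big)\E g_n+\E\big(g_n;\,\rho_n>s+\delta\big)\,.
\end{equation}

By the Skorokhod representation we may assume that $Z^n\to x+X$ locally uniformly, almost surely.
Suppose that $\rho_n>s+\delta$.
For a diffusion, this implies $Z^n[s,s+\delta]\in\cH^+_n$.
For a walk, either $Z^n$ is constant on $[s,s+\delta]$, or we can interpolate the vertices on which it lands during $(s,s+\delta]$.
The resulting path lies in $\cH^+_n$, and differs from $Z^n$ by at most the largest jump on this interval, which tends to $0$.
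Thus $B_{s,\delta}$ occurs whenever $\rho_n>s+\delta$ for infinitely many $n$.
Letting $n\to\infty$ in~\eqref{e:prelimit}, and using Fatou's lemma for the last term, gives~\eqref{e:fixed} with $g(X)$ in place of the indicator of $A$.
Such functions approximate that indicator in $L^1(\P)$, and~\eqref{e:fixed} follows.
\smallskip

\emph{Step 2: arrival times.}
Let $A$ be the event that $\tau<\infty$, that $p_\tau>a$, and that $x+X[t,\tau]\notin\cH^+$ for all $t<\tau$.
Since $\cH^+$ is stable under passing to subpaths, we have $A\in\cF_{\tau-}$, and it suffices to show that $\P(A)=0$.

Choose $A_j\in\cF_{\tau_j}$ with $\P(A_j\triangle A)\to0$.
Round $\tau_j$ up to a grid, fine enough that the resulting stopping times $\sigma_j$ satisfy $\P(\sigma_j\ge\tau)\to0$.
Apply~\eqref{e:fixed} to $A_j\cap\{\sigma_j=s\}\in\cF_s$, and sum over the grid:
\[
  \E\big(G_{\sigma_j}(X);A_j\big)\le\Big(a+\frac\delta\ell\Big)\P(A_j)+\P(A_j\cap B_{\sigma_j,\delta})\,.
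\]
On $A$ we have $\sigma_j\to\tau$ in probability.
If $A$ occurs and $\sigma_j<\tau\le\sigma_j+\delta$, then $x+X[\sigma_j,\tau]$ is non-constant and is not in $\cH^+$, so $B_{\sigma_j,\delta}$ does not occur.
Hence the last term tends to $0$.
Letting $j\to\infty$ and then $\delta\to0$ gives
\[
  \E(p_\tau;A)=\E\big(G_\tau(X);A\big)\le a\,\P(A)\,.
\]
As $p_\tau>a$ on $A$, this forces $\P(A)=0$.
\end{proof}

\subsection{From Regeneration to a Time Change (Lemma~\ref{l:regen}).}\label{s:regen}

Continuous processes that are Markov at exit times were studied by Harlamov, who represented them as time changes under regularity assumptions~\cite{Harlamov83}.
In our homogeneous setting there is a direct argument that needs no such assumptions.

\begin{proof}[Proof of Lemma~\ref{l:regen}]
Let $\tau_r$ be the first time that a path is at distance $r$ from the origin.
The process $r\mapsto\tau_r$ is increasing, so for all but countably many $r$ it is $\P$-almost surely right continuous at $r$.
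Choose such an $r$ with $\P(\tau_r<\infty)>0$.
On $\{\tau_r<\infty\}$, the path $\theta_{\tau_r}X$ is then almost surely not constant on any initial interval.
Consequently
\begin{equation}\label{e:instant}
  \tau_r\to0\quad\text{as }r\to0\,,\qquad\Q\text{-almost surely.}
\end{equation}

For $r>0$ let $T_0=0$ and $T_{k+1}=\inf\{t\ge T_k:|X_t-X_{T_k}|=r\}$.
Put $\zeta_k=T_{k+1}-T_k$ and $\xi_k=X_{T_{k+1}}-X_{T_k}$, with $\xi_k=0$ if $\zeta_k=\infty$.
For $k\ge1$, $T_k$ is an arrival time, and the pairs with index less than $k$ are $\cF_{T_k-}$-measurable.
By hypothesis, on $\{T_k<\infty\}$ the conditional law of $(\xi_k,\zeta_k)$ given these pairs is a fixed law determined by $\Q$ and $r$.
After the first infinite $\zeta_k$, continue the sequence with independent samples of this law.
We are then in the setting of Lemma~\ref{l:ctrw}, and the associated walk $Y$ satisfies $|X_t-Y_t|\le r$ for all $t$.

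As $r\to0$, $\zeta_0$ decreases to $S_0=\inf\{t:X_t\ne0\}$.
Define $N$ by
\[
  N^{-1}=|\E\xi_1|+\E|\xi_1|^2+\E(1-e^{-\zeta_1})\,.
\]
Then $N\to\infty$ by~\eqref{e:instant}.
Choose $r_j\to0$ along which the first two limits in~\eqref{e:array} exist, and the measures $N(1-e^{-t})\,\P(\zeta_1\in dt)$ converge weakly on $[0,\infty]$ to a measure $\nu$.
The third limit in~\eqref{e:array} then holds with
\[
  \Phi(\lambda)=\nu(\{\infty\})+\lambda\,\nu(\{0\})+\int_{(0,\infty)}\frac{1-e^{-\lambda t}}{1-e^{-t}}\,\nu(dt)\,,
\]
which is the exponent of a possibly killed subordinator.
Our choice of $N$ gives $|b|+\operatorname{tr}\sigma\sigma^T+\Phi(1)=1$.
By Lemma~\ref{l:ctrw}, it only remains to show that $\Phi$ is unbounded.

If $\sigma$ and $b$ both vanish, then $\Phi(1)=1$ and $S_s\to\infty$.
So $L^j_t$ is tight for each $t$, and~\eqref{e:YVL} gives $X\equiv0$, contrary to our assumption.
Hence there is $c>0$ with $\P(|V_1|>c)>0$.
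Also choose $t$ with $\P(S_0<t)>0$.
We have $V^j_1=X(S^j_1)-X(S^j_0)$ whenever $S^j_1<\infty$.
The portmanteau theorem therefore gives, for every $\eta>0$,
\[
  \P(S_0<t)\,\P(\tilde S_1<\eta)\,\P(|V_1|>c)
  \le\P\Big(\sup_{s\le t,\ 0\le s'-s\le\eta}|X_{s'}-X_s|>c\Big)\,.
\]
The right side vanishes as $\eta\to0$, because $X$ is continuous.
Thus $\lim_{\lambda\to\infty}e^{-\Phi(\lambda)}=\P(\tilde S_1=0)=0$, as required.
\end{proof}

\section{Centered Periodic Media (Theorem~\ref{t:periodic}).}\label{s:periodic}

We first deduce the theorem from Theorem~\ref{t:main} and Proposition~\ref{p:osc}, and then prove the proposition.

\subsection{Proof of Convergence.}

\begin{proof}[Proof of Theorem~\ref{t:periodic}]
The additive functional $t+A^n_t$ is continuous, finite, strictly increasing and invariant under lattice translations.
So the time change $\hat Z^n=Z^n\circ T^n$ is again a periodic diffusion (see~\cite[\S65]{Sharpe}).
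Let $M^n=h^n(\hat Z^n)-h^n(Z^n_0)$ and $\hat A^n_u=A^n(T^n_u)=u-T^n_u$.
Then $\hat A^n$ is $1$-Lipschitz, and
\[
  M^n\,,\qquad|M^n|^2-2\hat A^n\,,\qquad(M^n)^2+\phi_n(\hat Z^n)-\phi_n(Z^n_0)
\]
are martingales.
By the Burkholder--Davis--Gundy inequality, the pairs $(M^n,\hat A^n)$ are tight, and have bounded moments of all orders at each time.
Let $(X,\hat A)$ be a subsequential limit.
Since $\chi_n\to0$ uniformly, the media $\hat Z^n$ homogenize to $X$.

Proposition~\ref{p:osc} shows that the oscillation of $\phi_n$ tends to $0$.
Hence $X$, $|X|^2-2\hat A$ and the complex square $X^2$ are martingales.
In other words, the covariation matrix of $X$ is $\hat A$ times the identity.
If $\hat A\equiv0$ almost surely, then~\eqref{e:graph} holds with $S_0=\infty$.
Otherwise $X$ is not confined to a line.
By Theorem~\ref{t:main} it has the law of $\sigma W_{\hat L}+b\hat L$, where $\hat L$ is the inverse of an independent delayed subordinator $\hat S$.

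Comparing covariations shows that $\sigma\sigma^T$ is a positive multiple of the identity.
After a linear change of the parameter of $\hat S$, we may take $\sigma$ to be the identity, and then $\hat L$ is identified with $\hat A$.
Since $0=\E X_u=b\,\E\hat L_u$, we have $b=0$.
Since $\hat L$ is $1$-Lipschitz, $S_s=\hat S_s-s$ is non-decreasing, and is thus a delayed subordinator.
This proves~\eqref{e:graph}.

If the exponent of $S$ is unbounded, then $u\mapsto u-\hat L_u$ is a homeomorphism of $[0,\infty)$ with inverse $t\mapsto t+L_t$, and $\hat L(t+L_t)=L_t$.
The inverses of $T^n$ therefore converge jointly with~\eqref{e:graph}, and composing gives $Z^n\to W_L$.
\end{proof}

\subsection{An Oscillation Estimate for the Second Corrector (Proposition~\ref{p:osc}).}

If $\phi$ had large oscillation, there would be long paths on which it is nearly maximal, and others on which it is nearly minimal.
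Their translates cannot meet, which makes them straight and parallel.
They then act as barriers, and this contradicts the isotropy of the effective covariance.

\begin{proof}[Proof of Proposition~\ref{p:osc}]
By scaling we may take $\ep=1$.
Each component of $h(z)-h(z')$ then differs from that of $z-z'$ by at most $2$.
Let $u$ equal $\frac12\im\phi$ minus its minimum, and let $D=\max u$.
By~\eqref{e:correctors}, for every $c\in\R^2$ the process
\[
  N^c_t=\big(h_1(Z_t)-c_1\big)\big(h_2(Z_t)-c_2\big)+u(Z_t)
\]
is a local martingale.
Put $R=128$ and $K=(R+3)^2$.
We assume $D\ge10K$ and derive a contradiction.
This bounds the oscillation of $\im\phi$ by $20K$.
Rotating the plane by $\pi/4$ gives the same bound for $\re\phi$, and the proposition follows because $40K<10^6$.
\smallskip

\emph{Step 1: paths on which $u$ is nearly extremal.}
Start $Z$ at a maximum point $z_+$ of $u$, and stop it on the boundary of the square $\Sigma=z_++[-R,R]^2$.
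For $c=h(z_+)-(1,1)$ we have $N^c_0=D+1$.
By optional stopping, with positive probability $N^c>D$ up to and including the exit time.
On such a trajectory the product in $N^c$ exceeds $D-u\ge0$.
So both factors remain positive, and $u>D-K$.
The choice $c=h(z_+)+(1,1)$ similarly gives a trajectory on which both factors remain negative.

We obtain a path $\gamma_+$ in $\{u>D-K\}$, consisting of two arms from $z_+$ to $\partial\Sigma$.
In coordinates $(x,y)$ centered at $z_+$, one arm lies in $\{x>-3,\ y>-3\}$ and the other in $\{x<3,\ y<3\}$.
In the same way, from a minimum point $z_-$ and $c=h(z_-)\pm(1,-1)$, we obtain a path $\gamma_-$ in $\{u<K\}$.
In coordinates centered at $z_-$, its arms reach the boundary of $[-R,R]^2$, and lie in $\{x>-3,\ y<3\}$ and $\{x<3,\ y>-3\}$ respectively.
As $u$ is periodic, no lattice translate of $\gamma_-$ meets $\gamma_+$.
\smallskip

\emph{Step 2: the paths contain parallel straight pieces.}
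In coordinates centered at $z_+$, the path $\gamma_+$ avoids the two corner regions $\{x\le-3,\ y\ge3\}$ and $\{x\ge3,\ y\le-3\}$ of $\Sigma$, and separates them in $\Sigma$.
Translate $\gamma_-$ by a lattice vector so that $z_--z_+\in[-5,-3]\times[3,5]$.
Then $z_-$ lies in the first region.
Follow the first arm of $\gamma_-$ until it reaches the boundary of $z_-+[-R+5,R-5]^2$.
It stays in $\Sigma$, and so it does not enter the second region.
In coordinates centered at $z_-$, it therefore stays in
\[
  \{x>-3,\ y<3\}\setminus\{x\ge8,\ y\le-8\}\,,
\]
and it ends at $x=R-5$ or at $y=-R+5$.
Keep the part after its last visit to $x=8$ in the first case, or to $y=-8$ in the second.
This is a piece of $\gamma_-$ that traverses an axis-parallel rectangle of length $115$ and width $11$ the long way.

Reflecting in the horizontal axis and replacing $u$ by $D-u$ exchanges the roles of $\gamma_+$ and $\gamma_-$.
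So $\gamma_+$ has such a piece too.
If one rectangle were horizontal and the other vertical, a lattice translation bringing their centers within distance $1$ would make the pieces meet.
Hence they are parallel.
\smallskip

\emph{Step 3: the pieces act as barriers.}
Suppose that the rectangles are horizontal.
Start $Z$ at a minimum point $z_0$ of $\re\phi$, and let $\tau$ be its exit time from the box $z_0+(-32,32)\times(-15,15)$.
Each of the two pieces has lattice translates that cross this box from left to right, one above $z_0$ and one below it.
A trajectory that exits through the top or bottom must therefore visit both $\{u>D-K\}$ and $\{u<K\}$.

Take $c=h(z_0)$, so that $|N^c-u(Z)|\le K$ up to time $\tau$.
If $u(z_0)\le D/2$, apply Doob's inequality to the non-negative martingale $N^c+K$.
It shows that the probability of visiting $\{u>D-K\}$ by time $\tau$ is at most
\[
  \frac{D/2+K}{D-K}\le\frac23\,.
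\]
If $u(z_0)>D/2$, the martingale $D-N^c+K$ gives the same bound for visiting $\{u<K\}$.
In either case, $Z$ exits through a vertical side with probability at least $1/3$.
Writing $m=h(Z_\tau)-h(z_0)$, we find
\[
  \E m_1^2\ge\tfrac13\cdot30^2>17^2\ge\E m_2^2\,.
\]
On the other hand, \eqref{e:correctors} and optional stopping give
\[
  \E(m_1^2-m_2^2)=\re\phi(z_0)-\E\re\phi(Z_\tau)\le0\,,
\]
a contradiction.
If the rectangles are vertical, exchange the coordinates and start from a maximum point of $\re\phi$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{APZ21} B.~Amaziane, A.~Piatnitski and E.~Zhizhina, \emph{Homogenization of a diffusion in a high-contrast random environment and related Markov semigroups}, arXiv:2107.04901.

\bibitem{ADH90} T.~Arbogast, J.~Douglas, Jr.\ and U.~Hornung, \emph{Derivation of the double porosity model of single phase flow via homogenization theory}, SIAM J. Math. Anal. 21 (1990).

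\bibitem{ABK26a} S.~Armstrong, A.~Bou-Rabee and T.~Kuusi, \emph{Superdiffusion and anomalous regularization in self-similar random incompressible flows}, arXiv:2601.22142.

\bibitem{ABK26b} S.~Armstrong, A.~Bou-Rabee and T.~Kuusi, \emph{Anomalous scaling limit of a Brownian particle in a log-correlated potential}, arXiv:2610.12335.

\bibitem{BJJ} T.~Banakh, E.~Jab\l o\'nska and W.~Jab\l o\'nski, \emph{The continuity of additive and convex functions, which are upper bounded on non-flat continua in $\R^n$}, arXiv:1805.01997.

\bibitem{BCCR15} G.~Ben Arous, M.~Cabezas, J.~\v Cern\'y and R.~Royfman, \emph{Randomly trapped random walks}, Ann. Probab. 43 (2015).

\bibitem{BC07} G.~Ben Arous and J.~\v Cern\'y, \emph{Scaling limit for trap models on $\Z^d$}, Ann. Probab. 35 (2007).

\bibitem{BDG25} E.~Bonhomme, M.~Duerinckx and A.~Gloria, \emph{Homogenization of the stochastic double-porosity model}, arXiv:2502.02847.

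\bibitem{BCD07} M.~Briane and J.~Casado-D\'iaz, \emph{Asymptotic behaviour of equicoercive diffusion energies in dimension two}, Calc. Var. Partial Differential Equations 29 (2007).

\bibitem{CS02} M.~Camar-Eddine and P.~Seppecher, \emph{Closure of the set of diffusion functionals with respect to the Mosco-convergence}, Math. Models Methods Appl. Sci. 12 (2002).

\bibitem{Cerny11} J.~\v Cern\'y, \emph{On two-dimensional random walk among heavy-tailed conductances}, Electron. J. Probab. 16 (2011).

\bibitem{CW15} J.~\v Cern\'y and T.~Wassmer, \emph{Randomly trapped random walks on $\Z^d$}, Stochastic Process. Appl. 125 (2015).

\bibitem{CLR23} D.~Chelkak, B.~Laslier and M.~Russkikh, \emph{Dimer model and holomorphic functions on t-embeddings of planar graphs}, Proc. Lond. Math. Soc. 126 (2023).

\bibitem{CINP} S.~Cohn, G.~Iyer, J.~Nolen and R.~L.~Pego, \emph{Anomalous diffusion in comb-shaped domains and graphs}, Commun. Math. Sci. 18 (2020).

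\bibitem{DM82} C.~Dellacherie and P.-A.~Meyer, \emph{Probabilities and Potential B}, North-Holland, 1982.

\bibitem{HIKNP} M.~Hairer, G.~Iyer, L.~Koralov, A.~Novikov and Z.~Pajor-Gyulai, \emph{A fractional kinetic process describing the intermediate time behaviour of cellular flows}, Ann. Probab. 46 (2018).

\bibitem{HKP} M.~Hairer, L.~Koralov and Z.~Pajor-Gyulai, \emph{From averaging to homogenization in cellular flows: an exact description of the transition}, Ann. Inst. Henri Poincar\'e Probab. Stat. 52 (2016).

\bibitem{Harlamov83} B.~P.~Harlamov, \emph{Representation of a semi-Markov process as a time changed Markov process}, Teor. Veroyatnost. i Primenen. 28 (1983).

\bibitem{Lamperti62} J.~Lamperti, \emph{Semi-stable stochastic processes}, Trans. Amer. Math. Soc. 104 (1962).

\bibitem{LZ88} T.~Lyons and W.~Zheng, \emph{A crossing estimate for the canonical process on a Dirichlet space and a tightness result}, Ast\'erisque 157--158 (1988).

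\bibitem{MS08} M.~M.~Meerschaert and H.-P.~Scheffler, \emph{Triangular array limits for continuous time random walks}, Stochastic Process. Appl. 118 (2008).

\bibitem{Saks} S.~Saks, \emph{Theory of the Integral}, second edition, Warsaw, 1937.

\bibitem{Sharpe} M.~Sharpe, \emph{General Theory of Markov Processes}, Academic Press, 1988.

\bibitem{Young88} W.~R.~Young, \emph{Arrested shear dispersion and other models of anomalous diffusion}, J. Fluid Mech. 193 (1988).

\bibitem{ZM01} M.~P.~W.~Zerner and F.~Merkl, \emph{A zero-one law for planar random walks in random environment}, Ann. Probab. 29 (2001).

\end{thebibliography}
\end{document}
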